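\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{pbm}[thm]{Problem}
\newtheorem{qst}[thm]{Question}
\newtheorem*{mainthm}{Theorem}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\OI}{\mathcal{O}_\infty}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\dimRok}{\dim_{\mathrm{Rok}}}
\newcommand{\ca}{$C^*$-algebra}

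\title{Rokhlin dimension and traces for compact group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which compact group actions on nuclear \ca s have finite Rokhlin dimension, up to tensoring with the trivial action on the Jiang--Su algebra $\JS$. Let $\alpha$ be an action of a second countable compact group $G$ on a separable, unital, nuclear \ca\ $A$. We show that $\alpha\otimes\id_\JS$ has finite Rokhlin dimension if and only if, for every $G$-algebra $B$, every lower semicontinuous trace on $(A\otimes B)^G$ extends to $A\otimes B$. In that case two towers suffice. We do not assume simplicity, and we place no restriction on the traces of $A$ or on the dimension of $G$. The condition can be tested one primitive ideal at a time. For finite groups and for abelian groups, it says that all traces on $A\rtimes H$ are dual traces, for all closed subgroups $H$. For algebras of type I, it says that $G$ acts freely on the primitive ideal space.
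\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Rokhlin lemma of ergodic theory turns a soft hypothesis, the absence of fixed points, into towers. Its counterparts for von Neumann algebras underlie the classification of group actions on injective factors. For \ca s, towers of projections are obstructed by $K$-theory, and Hirshberg, Winter and Zacharias \cite{HWZ} proposed to use several towers of positive elements instead. The resulting invariant, the Rokhlin dimension, has become a standard tool for passing structural properties to crossed products.

Gardella \cite{G1} defined Rokhlin dimension for compact groups and compared it with the forms of noncommutative freeness studied by Phillips \cite{Phi}. He showed that, for Lie groups acting on commutative algebras, its finiteness is equivalent to freeness. When the towers are required to commute, there are $K$-theoretic obstructions \cite{G1,HP}. Problem 5.5 in \cite{G1} asks for the obstructions when they are not. Behind this is the question of what the Rokhlin lemma should be in this setting: which soft hypothesis is equivalent to finite Rokhlin dimension?

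Beyond the commutative case, the answers known to us concern simple algebras. For finite groups acting on Kirchberg algebras, the hypothesis is pointwise outerness \cite{BEMSW,GHS}. For finite groups acting on simple, nuclear, $\JS$-stable algebras with traces, Gardella, Hirshberg and Vaccaro \cite{GHV} showed that it is strong outerness, and that three towers suffice, under restrictions on the trace simplex. Work on removing such restrictions includes \cite{SW,OAI,G3}. For compact groups acting on Kirchberg algebras, Izumi \cite{Izu} characterized the related property of isometric shift absorption from \cite{GS}.

We answer the question for all compact groups and all nuclear algebras, after tensoring with the trivial action on $\JS$. In this paper, a trace is lower semicontinuous and may take the value $\infty$. In particular, ideals are encoded by the traces with values in $\{0,\infty\}$.

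\begin{mainthm}
Let $\alpha$ be an action of a second countable compact group $G$ on a separable, unital, nuclear \ca\ $A$. The following are equivalent.
\begin{enumerate}
\item $\dimRok(\alpha\otimes\id_\JS)<\infty$.
\item $\dimRok(\alpha\otimes\id_\JS)\leq1$.
\item For every $G$-algebra $B$, every trace on $(A\otimes B)^G$ extends to a trace on $A\otimes B$.
\item For every primitive ideal $P$ of $A$, the action of the stabilizer of $P$ on $A/P$ satisfies (3).
\end{enumerate}
If $G$ is finite or abelian, they are also equivalent to the following.
\begin{enumerate}
\setcounter{enumi}{4}
\item For every closed subgroup $H$ of $G$, every trace on $A\rtimes H$ is the dual of an invariant trace on $A$.
\end{enumerate}
\end{mainthm}

Thus, for actions that absorb $\id_\JS$, ideals and traces are the only obstructions. For non-simple algebras this appears to be new even when $G$ has order two. For general compact groups, Theorem \ref{thm:quasiproduct} gives a criterion that involves no auxiliary algebra $B$. As a consequence of (4), an action that is free on $\Prim(A)$ satisfies (2), however far $\Prim(A)$ is from being Hausdorff or finite dimensional. The tensor factor $\JS$ cannot be omitted from (2), because free actions on spaces can have arbitrarily large Rokhlin dimension.

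The proof replaces Rokhlin towers by a convex condition, which we call having \emph{linear towers}. Convexity allows us to verify it one factor representation at a time. Random matrices and a Schr\"oder--Bernstein argument then turn linear towers into two Rokhlin towers. Several ideas are borrowed. The passage from row and column estimates to norm estimates is due to Haagerup and Thorbj{\o}rnsen \cite{HT}. The separation argument for cones of completely positive maps follows Kirchberg and R{\o}rdam \cite{KR}. One of the two conditions in the definition of linear towers is a convex form of isometric shift absorption \cite{GS,Izu}. The idea of getting a second tower by conjugating a positive element $h$ to $1-h$ comes from \cite{BEMSW}; see also \cite{SWW}. In tracial representations we use the theorem of Masuda and Tomatsu \cite{MT}.

Section 2 fixes notation and states the results that we quote. In Section 3 we study condition (3), show that it is necessary, and extract its consequences for primitive quotients. Section 4 constructs the towers and proves the equivalence of (1)--(4); see Theorem \ref{thm:main}. Section 5 compares these conditions with other forms of freeness, and treats (5) in Theorem \ref{thm:abelian}. Section 6 lists some open problems.

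\section{Notation and preliminaries}

Compact groups are second countable and carry normalized Haar measure. A \emph{$G$-algebra} is a \ca\ with a point-norm continuous action of $G$. Actions on von Neumann algebras are point-weak* continuous. We write $C^G$ for the fixed point algebra and $E\colon C\to C^G$ for averaging. A vector is \emph{$G$-finite} if it lies in a finite dimensional continuous subrepresentation. Ideals are closed and two-sided. Tensor products are minimal and carry the diagonal action, and $\JS$ and $\OI$ carry the trivial action. The stabilizer of a primitive ideal $P$ is a closed subgroup, denoted by $G_P$.

\subsection{Rokhlin dimension}
Let $A_\infty=\ell^\infty(A)/c_0(A)$. Let $A_{\infty,\alpha}$ be the image in $A_\infty$ of the sequences on which $G$ acts continuously in the supremum norm. We give $C(G)$ the action by left translation.

\begin{df} (See Definition 3.2 in \cite{G1}.) Let $\alpha$ be an action of $G$ on a separable unital \ca\ $A$. We have $\dimRok(\alpha)\leq d$ if there are equivariant completely positive contractive order zero maps
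\[\varphi_0,\ldots,\varphi_d\colon C(G)\to A_{\infty,\alpha}\cap A'\qquad\text{with}\qquad\textstyle\sum_j\varphi_j(1)=1.\]
\end{df}

Completely positive contractive order zero maps on $C$ correspond to homomorphisms on $C_0((0,1])\otimes C$; see \cite{WZ}. When $C$ is unital, a completely positive map $\varphi$ has order zero if and only if $\varphi(x)\varphi(x')=\varphi(1)\varphi(xx')$ for all $x,x'$.

\subsection{Traces}
A \emph{trace} on $C$ is a lower semicontinuous, additive, homogeneous map $\tau\colon C_+\to[0,\infty]$ with $\tau(x^*x)=\tau(xx^*)$ for all $x\in C$. An ideal $J$ defines the trace $\tau_J$ that is $0$ on $J_+$ and $\infty$ elsewhere. We use the following standard facts; see \cite{Com,CZ,ERS}.
\begin{enumerate}
\item[(T1)] A trace is the supremum of an upward directed family of positive functionals. Hence, on a $G$-algebra, $\tau(E(c))=\int_G\tau(\alpha_g(c))\,dg$ for $c\geq0$.
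\item[(T2)] If $\tau$ has all the properties of a trace except lower semicontinuity, then its \emph{regularization} $c\mapsto\sup_{\ep>0}\tau((c-\ep)_+)$ is a trace. A trace that vanishes on an ideal descends to the quotient.
\item[(T3)] Traces on a corner of $C$ extend to $C$. The traces on $C\otimes\K$ are the maps $\tau\otimes\mathrm{Tr}$. If $\tau$ is a trace on $C$, then $\tau\circ(\id\otimes\tau_\JS)$ is a trace on $C\otimes\JS$, where $\tau_\JS$ is the tracial state of $\JS$.
\item[(T4)] The composition of a trace with a completely positive order zero map is a trace.
\end{enumerate}

\subsection{Two elementary lemmas}

\begin{lemma}\label{lem:prime}
Every nonzero ideal $J$ in a prime $G$-algebra contains a nonzero invariant ideal, and hence a nonzero invariant positive element.
\end{lemma}
\begin{proof}
Take $a\in J_+$ of norm one, and set $a'=(a-\frac12)_+$ and $U=\{u\in G\colon\|\alpha_u(a)-a\|<\frac12\}$. Then $a'\in\alpha_u(J)$ for all $u\in U$. Cover $G$ by sets $g_1U,\ldots,g_rU$. The ideals generated by $\alpha_{g_1}(a'),\ldots,\alpha_{g_r}(a')$ have nonzero intersection by primeness, and this intersection lies in $\bigcap_{g\in G}\alpha_g(J)$.
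\end{proof}

\begin{lemma}\label{lem:dominate}
Given finitely many $G$-finite functionals on a unital $G$-algebra, there is an invariant state $\phi$ such that each of them is a linear combination of positive functionals dominated by $\phi$. For normal functionals on a von Neumann algebra with separable predual, $\phi$ can be taken normal and faithful.
\end{lemma}
\begin{proof}
By the orthogonality relations, a $G$-finite functional $\omega$ equals $\int_G f(g)\,\omega\circ\alpha_g\,dg$ for some $f\in C(G)$. Write $f$ and $\omega$ as linear combinations of positive contractions $f_i$ and positive functionals $\omega_l$. Then $\int_G f_i(g)\,\omega_l\circ\alpha_g\,dg\leq\omega_l\circ E$. Let $\phi$ be the normalized sum of all the functionals $\omega_l\circ E$. In the second case, include a faithful normal invariant state in the sum.
\end{proof}

\subsection{Quoted results}

\begin{thm}\label{thm:HT} (Theorems 7.1 and 8.7 in \cite{HT}.)
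Let $A$ be a unital exact \ca\ and let $b_1,\ldots,b_r\in M_{p,q}(A)$. Let $Y_1^{(K)},\ldots,Y_r^{(K)}$ be independent $K\times K$ random matrices whose entries are independent complex Gaussians with mean $0$ and variance $1/K$. Set $S_K=\sum_kb_k\otimes Y_k^{(K)}$. Almost surely,
\[\limsup_{K\to\infty}\|S_K\|\leq\Big\|\sum_kb_k^*b_k\Big\|^{1/2}+\Big\|\sum_kb_kb_k^*\Big\|^{1/2}.\]
If $\sum_kb_k^*b_k=c\cdot1$ with $c\geq1$, and $\sum_kb_kb_k^*\leq1$, then almost surely
\[\liminf_{K\to\infty}\min\mathrm{sp}(S_K^*S_K)\geq(\sqrt c-1)^2.\]
\end{thm}

An action of $H$ on a factor $M$ is \emph{minimal} if it is faithful and $(M^H)'\cap M=\C$.

\begin{thm}\label{thm:MT} (See \cite{MT}.)
Any two minimal actions of a compact group on the hyperfinite II$_1$ factor $\R$ are conjugate.
\end{thm}

\begin{lemma}\label{lem:flip}
Let $k_n\in\JS$ be positive contractions whose spectral distributions with respect to $\tau_\JS$ converge weakly to Lebesgue measure on $[0,1]$. Then there are unitaries $v_n\in\JS$ with $\|v_nk_nv_n^*+k_n-1\|\to0$.
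\end{lemma}
\begin{proof}
Set $k_n'=1-k_n$ and fix $r>0$. For large $n$, the distribution functions of $k_n$ and $k_n'$ are uniformly within $r/3$ of that of Lebesgue measure. Strict comparison in $\JS$ then gives $(k_n-t-r)_+\precsim(k_n'-t)_+$ and $(k_n'-t-r)_+\precsim(k_n-t)_+$ for all $t\geq0$. The algebra $\JS$ has stable rank one; see \cite{Ror} for both properties. By the theorem of Ciuperca and Elliott \cite{CE}, these relations bound the distance between the unitary orbits of $k_n$ and $k_n'$ by a universal multiple of $r$.
\end{proof}

\section{$T$-freeness for compact group actions}

The following name is modeled on the $K$-freeness of \cite{Phi}, with traces in place of $K$-theory.

\begin{df}
An action of $G$ on $C$ \emph{separates traces} if every trace on $C^G$ extends to a trace on $C$. An action of $G$ on $A$ is \emph{$T$-free} if the action on $A\otimes B$ separates traces for every $G$-algebra $B$.
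\end{df}

\begin{rem}\label{rem:basic}
By (T1), a trace $\sigma$ on $C^G$ extends to $C$ if and only if $\sigma\circ E$ is a trace on $C$. We note two consequences.

(1) If the action separates traces, then every ideal $J$ of $C^G$ equals $I^G$ for an invariant ideal $I$ of $C$. Indeed, take $I$ to be the kernel of the trace $\tau_J\circ E$.

(2) Identify $C\rtimes G$ with $(C\otimes\K(L^2(G)))^G$. The \emph{dual} of an invariant trace $\tau$ on $C$ is the restriction of $\tau\otimes\mathrm{Tr}$. Thus all traces on $C\rtimes G$ are dual if and only if the action on $C\otimes\K(L^2(G))$ separates traces. In this case, the action on $C\otimes\B(V)$ separates traces for every finite dimensional representation $V$. This follows from (T3), since $(C\otimes\B(V))^G$ is a corner of $(C\rtimes G)\otimes\K$.
\end{rem}

We first show that $T$-freeness is necessary. The maps used in the proof come from \cite{G2}, and the corresponding statement about ideals is in \cite{GHS}.

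\begin{thm}\label{thm:necessary}
Let $\alpha$ be an action of $G$ on a separable unital \ca\ $A$. If $\dimRok(\alpha\otimes\id_\JS)<\infty$, then $\alpha$ is $T$-free.
\end{thm}
\begin{proof}
By (T3), $\alpha$ is $T$-free if $\alpha\otimes\id_\JS$ is. We may therefore assume that $\alpha$ itself has towers $\varphi_0,\ldots,\varphi_d$. Let $B$ be a $G$-algebra, let $\gamma$ be the action on $C=A\otimes B$, and let $\sigma$ be a trace on $C^G$.

The formula $\Theta_j(f\otimes c)=\varphi_j(f)c$ defines an equivariant order zero map $\Theta_j\colon C(G,C)\to C_{\infty,\gamma}$. For $c\in C$, the function $\kappa(c)(g)=\gamma_g(c)$ is a fixed point of $C(G,C)$. Fixed points of $C_{\infty,\gamma}$ are represented by sequences in $C^G$, by averaging. Hence $\psi_j=\Theta_j\circ\kappa$ is an order zero map from $C$ to $(C^G)_\infty$, and $\sum_j\psi_j(c)=c$ for $c\in C^G$.

Fix a free ultrafilter $\omega$. The regularization of $(c_n)_n\mapsto\lim_\omega\sigma(c_n)$ vanishes on $c_0(C^G)$. By (T2) it gives a trace $\sigma_\omega$ on $(C^G)_\infty$, which extends $\sigma$. By (T4), $\sum_j\sigma_\omega\circ\psi_j$ is a trace on $C$, and it extends $\sigma$.
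\end{proof}

\begin{prop}\label{prop:permanence}
$T$-freeness passes to quotients by invariant ideals and to restrictions to closed subgroups.
\end{prop}
\begin{proof}
For quotients, pull back a trace $\sigma$ along the quotient map. The trace identity for $\sigma\circ E$ then descends.

Let $H$ be a closed subgroup, let $B$ be an $H$-algebra, and set $C=A\otimes B$. Let $\Ind(C)$ be the $G$-algebra of continuous functions $x\colon G\to C$ with $x(gh)=h^{-1}\cdot x(g)$ for $h\in H$. It is isomorphic to $A\otimes\Ind(B)$. Evaluation at the identity maps $\Ind(C)$ onto $C$ and identifies $\Ind(C)^G$ with $C^H$. So if $\sigma$ is a trace on $C^H$, then $\tau=\sigma\circ E$ is a trace on $\Ind(C)$.

Choose $f_n\in C(G/H)_+$ with integral one and with supports shrinking to the trivial coset. The regularization of $x\mapsto\lim_\omega\tau(f_nx)$ vanishes on the kernel of evaluation, so it defines a trace on $C$. This trace extends $\sigma$, because $\tau(f_nx)=\sigma(x)$ for invariant $x\geq0$.
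\end{proof}

\subsection{Actions on primitive quotients}
Let $C$ be a separable, unital, prime $H$-algebra. A \emph{covariant factor representation} of $C$ is an equivariant, weakly dense inclusion $C\subseteq M$, where $M$ is a factor with separable predual and an action of $H$. We call it \emph{traceable} if some nonzero positive element of $C$ has finite support projection in $M$. We consider three conditions on the action of $H$ on $C$.
\begin{enumerate}
\item[(F1)] Every trace on $C\rtimes H$ is dual.
\item[(F2)] If $B$ is a unital prime $H$-algebra, then every nonzero ideal of $(C\otimes B)^H$ contains a nonzero element $a\otimes b$ with $a\in C^H_+$ and $b\in B^H_+$.
\item[(F3)] For every traceable covariant factor representation $C\subseteq M$, the action on $M$ is minimal.
\end{enumerate}

Let $\pi\colon H\to U(n)$ be a representation. A \emph{$\pi$-row} in $C$ is a row $y=(y_1,\ldots,y_n)$ of elements of $C$ with $\alpha_h(y)=y\pi(h)$ for all $h\in H$.

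\begin{lemma}\label{lem:full}
Assume (F1). Then the action on $C$ is faithful. Moreover, let $C\subseteq M$ be a covariant factor representation, and let $a\in C^H_+$ be nonzero. Then the support projections of the elements $y^*ay\in M_n(M)$, where $y$ runs over the $\pi$-rows in $C$, have supremum $1$.
\end{lemma}
\begin{proof}
Let $H$ act on $M_{1+n}$ by $\Ad(1\oplus\pi)$. By Remark \ref{rem:basic}, the ideal generated by $a\oplus0$ in $(C\otimes M_{1+n})^H$ is $(I\otimes M_{1+n})^H$ for a nonzero invariant ideal $I$ of $C$. Its lower right corner is the closed span of the elements $y^*ay'$, for $\pi$-rows $y$ and $y'$. This corner contains $I^H\otimes1_n$, and $I^H$ contains an approximate unit for $I$, which converges strongly to $1$ in $M$. This gives the second claim. Taking $a=1$ shows that every irreducible representation has a nonzero row, which gives the first.
\end{proof}

\begin{rem}\label{rem:traceable}
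Let $C\subseteq M$ be traceable. Then $M$ is semifinite, and its trace $\tau$ is invariant because $H$ is compact. The elements of $C$ that are norm limits of elements of $M$ with finite support form a nonzero invariant ideal. Choose an invariant strictly positive element $c$ of this ideal. Let $p_k\in M^H$ be the support of $(c-\frac1k)_+$, and let $C_k$ be the hereditary subalgebra of $C$ that $(c-\frac1k)_+$ generates. Then $\tau(p_k)<\infty$, the projections $p_k$ increase to $1$, and $C_k$ is weakly dense in $p_kMp_k$. It follows that
\begin{equation}\label{eq:scalar}
z\in(M^H)'\cap M\text{ is a scalar if }\tau(abz)=\tau(baz)\text{ for all }k\text{ and all }a,b\in C_k.
\end{equation}
Indeed, the hypothesis makes $zp_k$ central in $p_kMp_k$ for every $k$.
\end{rem}

\begin{prop}\label{prop:F}
If $C$ is nuclear and the action is $T$-free, then (F1), (F2) and (F3) hold.
\end{prop}
\begin{proof}
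For (F1), take $B=\K(L^2(H))$.

For (F2), a nonzero ideal of $(C\otimes B)^H$ is $I^H$ for a nonzero ideal $I$ of $C\otimes B$. By Kirchberg's slice lemma, $I$ contains $I_1\otimes I_2$ for nonzero ideals $I_1$ of $C$ and $I_2$ of $B$. Now apply Lemma \ref{lem:prime} to $I_1$ and $I_2$.

For (F3), the action is faithful by Lemma \ref{lem:full}. Use the notation of Remark \ref{rem:traceable}. Let $N$ be the algebra of elements of $(M^H)'\cap M$ with norm-continuous orbit. It is weakly dense in this relative commutant. Since $C$ is nuclear, $C\otimes N^{\mathrm{op}}$ acts on $L^2(M,\tau)$ by left and right multiplication. Its fixed point algebra preserves $L^2(M^H,\tau)$ and commutes with the right action of $M^H$. We therefore get a homomorphism
\[m\colon(C\otimes N^{\mathrm{op}})^H\to M^H.\]
It satisfies $m(E(a\otimes z))=E(az)$, because $N$ commutes with $M^H$. By $T$-freeness, $\tau\circ m\circ E$ is a trace on $C\otimes N^{\mathrm{op}}$. This trace is bounded on $C_k\otimes N^{\mathrm{op}}$, where it is given by $a\otimes z\mapsto\tau(az)$. Thus $\tau(abz)=\tau(baz)$ for $a,b\in C_k$ and $z\in N$, and $N=\C$ by \eqref{eq:scalar}.
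\end{proof}

\section{Construction of Rokhlin towers}

Let $\pi\colon G\to U(n)$ be a representation. For a $G$-algebra $A$, we write $A_\pi$ for $M_n(A)$ with the action $\alpha\otimes\Ad(\pi)$. A $\pi$-row $y$ defines an equivariant completely positive map
\[\Phi_y\colon A\to A_\pi,\qquad\Phi_y(a)=y^*ay=(y_i^*ay_j)_{i,j}.\]
The row $\overline y=(y_1^*,\ldots,y_n^*)$ is a $\overline\pi$-row, and $\Phi_{\overline y}(a)=(y_iay_j^*)_{i,j}$. We set $\iota(a)=a\otimes1_n$.

\begin{df}\label{df:linear}
An action of $G$ on a unital \ca\ $A$ has \emph{linear towers} if, for every $\pi$, the pair $(\iota,\iota)$ is a point-norm limit of finite sums of pairs $(\Phi_y,\Phi_{\overline y})$, where $y$ is a $\pi$-row in $A$.
\end{df}

For example, if $A=C(G)$, then the rows of the function $g\mapsto\pi(g)^*$ give $(\iota,\iota)$ exactly. We point out that Definition \ref{df:linear} involves no orthogonality and no bound on the number of summands.

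\subsection{From linear towers to two towers}

\begin{thm}\label{thm:towers}
Let $\alpha$ be an action of $G$ on a separable, unital, exact \ca\ $A$. If $\alpha$ has linear towers, then $\dimRok(\alpha\otimes\id_\JS)\leq1$.
\end{thm}

We need two lemmas. The first says that, after adding a matrix algebra with the trivial action, representations of $G$ can be compared over $A$ by their dimensions alone.

\begin{lemma}\label{lem:isometry}
Let $A$ and $\alpha$ be as in Theorem \ref{thm:towers}, with linear towers. Let $V$ and $W$ be finite dimensional unitary representations with $\dim V>\dim W\geq1$. Let $F\subseteq A$ be finite and let $\ep>0$. For all sufficiently large $K$, there is an invariant isometry
\[v\in\B(W,V)\otimes A\otimes M_K\]
with $\|av-va\|<\ep$ for all $a\in F$. Here $G$ acts trivially on $M_K$.
\end{lemma}
\begin{proof}
Assume that $F=F^*$ and $1\in F$, and set $c=\dim V/\dim W>1$. We write $\approx$ for equalities whose error can be made as small as we like by the choice of the approximation in Definition \ref{df:linear}.

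The invariant elements of $\B(W,V)\otimes A$ are the matrices whose entries form a $(\overline V\otimes W)$-row. After rescaling, linear towers give invariant elements $X_1,\ldots,X_r\in\B(W,V)\otimes A$ with
\[\sum_kX_k^*aX_k\approx c\,a\qquad\text{and}\qquad\sum_kX_kaX_k^*\approx a\]
for all $a\in F\cdot F$. Multiply all the $X_k$ on the right by a suitable invariant positive element close to $1$. We may then also assume that $\sum_kX_k^*X_k=c'\cdot1$ with $c'\approx c$, and that $\sum_kX_kX_k^*\leq1$.

For $a\in F$, set $b_k=aX_k-X_ka$. Expanding the products gives $\sum_kb_k^*b_k\approx0$ and $\sum_kb_kb_k^*\approx0$. Apply Theorem \ref{thm:HT} to the $X_k$, and to the $b_k$ for each $a\in F$. Almost surely, for all large $K$, the invariant element $X=\sum_kX_k\otimes Y_k^{(K)}$ has the following properties. The spectrum of $X^*X$ lies in a compact subset of $(0,\infty)$ that depends only on $c$, and $aX\approx Xa$ for $a\in F$. Take $v=X(X^*X)^{-1/2}$.
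\end{proof}

The second lemma is a finite dimensional model for one tower. It uses the usual cut-off by a quasicentral approximate unit.

\begin{lemma}\label{lem:model}
Let $\rho$ be a self-conjugate finite dimensional representation of $G$ containing the trivial one, and let $L\geq2$ be an integer. There are a finite dimensional representation $W=W_0\oplus\cdots\oplus W_L$ and an equivariant completely positive contraction $\varphi\colon C(G)\to\B(W)$ with the following properties.
\begin{enumerate}
\item If $f$ is in the span of the coefficients of $\rho$ and $f'\in C(G)$, then
\[\|\varphi(f)\varphi(f')-\varphi(1)\varphi(ff')\|\leq\|f\|\|f'\|/L.\]
\item $\varphi(1)$ vanishes on $W_0$, and $\|\varphi(1)-h_W\|\leq1/L$, where $h_W=\sum_j\frac jL1_{W_j}$.
\item The dimensions $N_j=\dim W_j$ satisfy $N_0>N_1>\cdots>N_L\geq1$ and $N_0/N_L\leq(L^2+1)/(L^2-L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
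Let $\Hi_k\subseteq L^2(G)$ be the span of the products of $k$ coefficients of $\rho$, and let $P_k$ be the projection onto it. These spaces are invariant and increasing, and $\dim\Hi_k$ grows at most polynomially. Set $m_j=L^2-j$ for $0\leq j\leq L$. By polynomial growth, we can choose $n\geq1$ such that $d=\dim\Hi_n$ and $W'=\Hi_{n+2L-1}$ satisfy
\begin{equation}\label{eq:folner}
(\dim W'-d)\sum_jm_j<d.
\end{equation}
Set $R=\frac1{2L}\sum_{k=n}^{n+2L-1}P_k$, and define $\varphi'\colon C(G)\to\B(W')$ by $\varphi'(f)=R^{1/2}fR^{1/2}$. This map is equivariant.

For $f$ as in (1), both $f$ and $\overline f$ map $\Hi_k$ into $\Hi_{k+1}$. Hence
\[[f,P_k]=(P_{k+1}-P_k)f(P_k-P_{k-1})-(P_k-P_{k-1})f(P_{k+1}-P_k).\]
Summing over $k$ and using orthogonality gives $\|[f,R]\|\leq\|f\|/L$. Since
\[\varphi'(f)\varphi'(f')-\varphi'(1)\varphi'(ff')=R^{1/2}[f,R]f'R^{1/2},\]
the map $\varphi'$ satisfies (1).

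Let $\varphi$ be the direct sum, over $0\leq j\leq L$, of $m_j$ copies of $\frac jL\varphi'$. It also satisfies (1). Let $W_j$ be the spectral subspace of $\varphi(1)$ for the interval $(\frac{j-1}L,\frac jL]$. Then (2) holds. Since $R$ is the identity on $\Hi_n$, we have $N_j\geq m_jd$ for all $j$. Counting the total dimension and using \eqref{eq:folner} gives $N_j<(m_j+1)d$. These two inequalities imply (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:towers}]
Fix a finite set $F\subseteq A$, and take $\rho$, $L$, $W$ and $\varphi$ as in Lemma \ref{lem:model}. Let $U=U_0\oplus\cdots\oplus U_L$ be a \emph{trivial} representation with $\dim U_j=N_j$, and set $h_U=\sum_j\frac jL1_{U_j}$. We will move $\varphi$ from $W$ to $U$.

Since $N_j<N_{j-1}$, Lemma \ref{lem:isometry} gives an integer $K$ and invariant isometries
\[s_j\in\B(W_j,U_{j-1})\otimes A\otimes M_K,\qquad t_j\in\B(U_j,W_{j-1})\otimes A\otimes M_K\qquad(1\leq j\leq L)\]
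that commute with $F$ as nearly as we wish. Define projections $q_j\leq1_{W_j}$ and $q_j'\leq1_{U_j}$ by descending recursion: set $q_L=1_{W_L}$, $q_L'=0$, and
\[q_{j-1}'=s_jq_js_j^*,\qquad q_{j-1}=1_{W_{j-1}}-t_j(1_{U_j}-q_j')t_j^*.\]
Put
\[u=\sum_{j=1}^Ls_jq_j+\sum_{j=1}^L(1_{U_j}-q_j')t_j^*\in\B(W,U)\otimes A\otimes M_K.\]
The summands are invariant partial isometries. The term $s_jq_j$ takes $q_j$ to $q_{j-1}'$, and the term $(1_{U_j}-q_j')t_j^*$ takes $1_{W_{j-1}}-q_{j-1}$ to $1_{U_j}-q_j'$. The initial projections are therefore mutually orthogonal, and so are the final ones. Each summand changes the index $j$ by one. Hence $u$ is a partial isometry, and
\[u^*u\geq1-1_{W_0},\qquad uu^*\geq1-1_{U_0},\qquad\|uh_W-h_Uu\|\leq1/L.\]
Moreover, $u$ is a polynomial in the $s_j$, the $t_j$ and their adjoints, and this polynomial depends only on $L$. So we may arrange that $\|au-ua\|<1/L$ for $a\in F$.

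Identify $\B(U)\otimes M_K$ with $M_m$, and set $h=h_U\otimes1_K$. Define
\[\psi\colon C(G)\to A\otimes M_m,\qquad\psi(f)=u\varphi(f)u^*.\]
This is a completely positive contraction, and it is equivariant for the trivial action on $M_m$. It satisfies estimate (1) of Lemma \ref{lem:model}, because $u^*u$ acts as a unit on the range of $\varphi$. Taking $F=F^*$, we have $\|[\psi(f),a]\|\leq2\|f\|/L$ for $a\in F$. Finally, $h_Uuu^*=h_U$, so $\|\psi(1)-1\otimes h\|\leq2/L$.

Choose a completely positive contractive order zero map $\theta\colon M_m\to\JS$ with $\tau_\JS(\theta(1))>1-1/L$; see \cite{RW}. Then $\Theta=\id_A\otimes\theta$ is an equivariant $A$-bimodule map with $\Theta(x)\Theta(x')=\Theta(1)\Theta(xx')$. Hence $\Theta\circ\psi\colon C(G)\to A\otimes\JS$ satisfies the same three estimates as $\psi$, with $\theta(h)$ in place of $h$.

Now let $L\to\infty$. Use increasing finite sets $F_L$ with dense union, and increasing representations $\rho_L$ that eventually contain every irreducible representation. Write $\kappa_L$ for the resulting maps $\Theta\circ\psi$, and $k_L$ for the elements $\theta(h)$. By (3) of Lemma \ref{lem:model} and the choice of $\theta$, the spectral distribution of $k_L$ converges to Lebesgue measure. Let $v_L\in\JS$ be the unitaries given by Lemma \ref{lem:flip}. Identify $\JS$ with its infinite tensor power, and place the $L$-th copy of $\JS$ in the $L$-th factor. Then
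\[\varphi_0=(\kappa_L)_L\qquad\text{and}\qquad\varphi_1=(\Ad(1\otimes v_L)\circ\kappa_L)_L\]
are completely positive contractive order zero maps into the central sequence algebra of $A\otimes\JS$. Every term of these sequences is equivariant, so the maps are equivariant and take values in the continuous part. They satisfy $\varphi_0(1)+\varphi_1(1)=1$.
\end{proof}

\subsection{Linear towers in a factor representation}

\begin{prop}\label{prop:factor}
Let $C$ be a separable, unital, prime, nuclear $H$-algebra satisfying (F1), (F2) and (F3). Let $C\subseteq M$ be a covariant factor representation, and let $F\subseteq C$ be a finite dimensional invariant subspace. For every $\pi$, the pair $(\iota,\iota)$ belongs to the weak* closed convex cone in
\[\Hom(F,M_\pi)\oplus\Hom(F,M_{\overline\pi})\]
generated by the pairs $(\Phi_y,\Phi_{\overline y})$, where $y$ is a $\pi$-row in $M$.
\end{prop}

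We point out that the proof has two quite different cases. In a traceable representation, a single central sequence of rows produces both coordinates. Otherwise, the two coordinates can be produced separately.

\begin{proof}
If $H$ is trivial, use the rows of the identity matrix. We assume from now on that $H$ is nontrivial.

\emph{Case 1: the representation is traceable.} The factor $M$ is injective and semifinite, and the action is minimal by (F3). It follows that $M$ is not of type I, since a unitary that implements some $\alpha_h$ commutes with $M^H$. The algebra $M^H$ is a factor, and it contains nonzero finite projections of $M$ by Remark \ref{rem:traceable}. By Connes' theorem \cite{Con}, $M$ is therefore equivariantly isomorphic to $\R$ or to $\R\,\overline\otimes\,\B(\ell^2)$, with a minimal action $\gamma$ on $\R$ and the trivial action on $\B(\ell^2)$.

The infinite tensor power of $\gamma$ is again minimal, so it is conjugate to $\gamma$ by Theorem \ref{thm:MT}. Since $\gamma$ is faithful, every irreducible representation occurs in this tensor power with infinite multiplicity. Hence there is a $\pi$-row $y$ in $\R$ with $\tau(y_i^*y_j)=\delta_{ij}$, and then also $\tau(y_iy_j^*)=\delta_{ij}$. Write $\R$ as its infinite tensor power, and let $y^{(k)}$ be the copy of $y$ in the $k$-th factor. Then $\Phi_{y^{(k)}}\to\iota$ and $\Phi_{\overline{y^{(k)}}}\to\iota$ in the point-weak* topology.

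\emph{Case 2: the representation is not traceable.} We show that $(\iota,0)$ belongs to the cone. The same statement for $\overline\pi$ shows that $(0,\iota)$ belongs to it, which finishes the proof.

Let $\mathcal C$ be the set of maps $C\to M_\pi$ that are point-weak* limits of $\Phi_{y_\lambda}$, for bounded nets $(y_\lambda)$ of $\pi$-rows in $M$ with $y_\lambda y_\lambda^*\to0$ weak*. For such a net, $\Phi_{\overline{y_\lambda}}\to0$. So $(\Phi,0)$ belongs to the cone for every $\Phi\in\mathcal C$. By the Hahn--Banach theorem, it suffices to prove the following: if $\Lambda$ is a weak* continuous real-linear functional on $\Hom(F,M_\pi)$ that is nonnegative on $\mathcal C$, then $\Lambda(\iota)\geq0$.

\emph{Step 1: $\Lambda$ as an element of a fixed point algebra.} All the maps in question are equivariant, so we may average $\Lambda$ over $H$. Then $\Lambda(\Phi)=\mathrm{Re}\sum_k\omega_k(\Phi(a_k))$, where $(a_k)$ is a basis of $F$ and the $\omega_k$ are $H$-finite normal functionals on $M_\pi$. Choose a faithful normal invariant state as in Lemma \ref{lem:dominate}, with GNS vector $\xi$. Then $\omega_k(x)=\langle xb_k\xi,\xi\rangle$ for a unique $b_k$ in the commutant $M_\pi'$. By uniqueness, $b_k$ is $H$-finite.

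Let $B$ be the algebra of elements of $M_\pi'$ with norm-continuous orbit. It is weakly dense in a factor, hence prime. Since $C$ is nuclear, a completely positive map $\Phi\colon C\to M_\pi$ defines a positive functional on $C\otimes B$ by
\[\mu_\Phi(a\otimes b)=\langle\Phi(a)b\xi,\xi\rangle.\]
This functional is invariant when $\Phi$ is equivariant. Set $D=(C\otimes B)^H$, and let $T\in D$ be the real part of $E(\sum_ka_k\otimes b_k)$. Then $\Lambda(\Phi)=\mu_\Phi(T)$ for every equivariant completely positive $\Phi$. It therefore suffices to show that $T\geq0$.

\emph{Step 2: an ideal.} Let $\mathcal S$ be the norm closure of $\{\mu_\Phi|_D\colon\Phi\in\mathcal C\}$. We claim that $\mu(S^*\cdot S)\in\mathcal S$ whenever $\mu\in\mathcal S$ and $S\in D$. By density, we may assume that $\mu=\mu_\Phi$, with $\Phi=\lim\Phi_{y_\lambda}$ in $\mathcal C$. We may also assume that $S=\sum_lc_l\otimes b_l'$, where $(c_l)$ is a basis of a finite dimensional invariant subspace of $C$. Then
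\[\mu_\Phi(S^*(a\otimes b)S)=\sum_{l,m}\langle\Phi(c_l^*ac_m)\,b\,b_m'\xi,b_l'\xi\rangle.\]
Approximate each vector $b_l'\xi$ by $r_l\xi$ with $r_l\in M_\pi$. By averaging, we can do this with $\sum_lc_l\otimes r_l$ invariant. The functional above is then close in norm to $\mu_{\Phi'}$, where
\[\Phi'(a)=\sum_{l,m}r_l^*\Phi(c_l^*ac_m)r_m.\]
Invariance of $\sum_lc_l\otimes r_l$ implies that $y_\lambda'=\sum_lc_ly_\lambda r_l$ is a $\pi$-row. We have $\Phi_{y_\lambda'}\to\Phi'$, and $y_\lambda'y_\lambda'^*$ is bounded by a fixed multiple of $\sum_lc_ly_\lambda y_\lambda^*c_l^*$, which tends to $0$. So $\Phi'\in\mathcal C$, which proves the claim.

By the claim,
\[J=\{x\in D\colon\mu(x^*x)=0\text{ for all }\mu\in\mathcal S\}\]
is an ideal of $D$. Every $\mu\in\mathcal S$ satisfies $\mu(T)\geq0$. Taking $S=T_-^{1/2}$ in the claim gives $-\mu(T_-^2)\geq0$, so $T_-\in J$. It remains to show that $J=0$.

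\emph{Step 3: spectral projections are properly infinite.} Let $a\in C^H_+$, let $0<\ep<\|a\|$, and let $p$ be the support of $(a-\ep)_+$. We claim that $p$ is properly infinite in $M^H$. Otherwise there is a normal trace $\sigma$ on $M^H$ with $0<\sigma(p)<\infty$. By (F1) and Remark \ref{rem:basic}, $\sigma\circ E$ is a trace on $C$. On $pMp$, it is a nonzero normal positive functional. It is tracial on the weakly dense hereditary subalgebra of $C$ generated by $(a-\ep)_+$, hence on $pMp$. So $p$ is finite in the factor $M$, contrary to the assumption of Case 2.

\emph{Step 4: $J=0$.} Suppose not. By (F2), $J$ contains a nonzero element $a\otimes b$ with $a\in C^H_+$ and $b\in B^H_+$. Take $\ep$ and $p$ as in Step 3. Choose partial isometries $w_k\in M^H$ with $w_k^*w_k=p$ and with mutually orthogonal ranges under $p$.

Let $y$ be a $\pi$-row in $C$. The rows $w_ky$ are bounded, and $w_kyy^*w_k^*\to0$. So any point-weak* cluster point $\Phi$ of the maps $\Phi_{w_ky}$ belongs to $\mathcal C$. It satisfies $\Phi(a)\geq\ep y^*py$. Since $a\otimes b\in J$, we get
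\[0=\mu_\Phi(a\otimes b)\geq\ep\,\|(y^*py)^{1/2}b^{1/2}\xi\|^2.\]
By Lemma \ref{lem:full} applied to $(a-\ep)_+$, the supports of the elements $y^*py$ have supremum $1$. Hence $b^{1/2}\xi=0$. As $\xi$ is separating for $M_\pi'$, we get $b=0$, a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $\alpha$ be an action of a second countable compact group $G$ on a separable, unital, nuclear \ca\ $A$. The following are equivalent.
\begin{enumerate}
\item $\dimRok(\alpha\otimes\id_\JS)<\infty$.
\item $\dimRok(\alpha\otimes\id_\JS)\leq1$.
\item $\alpha$ is $T$-free.
\item For every $P\in\Prim(A)$, the action of $G_P$ on $A/P$ is $T$-free.
\item For every $P\in\Prim(A)$ and every closed subgroup $H$ of $G_P$, the action of $H$ on $A/P$ satisfies (F1), (F2) and (F3).
\item $\alpha$ has linear towers.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (2) implies (1). Theorem \ref{thm:necessary} shows that (1) implies (3). Propositions \ref{prop:permanence} and \ref{prop:F} show that (3) implies (4) and that (4) implies (5). Theorem \ref{thm:towers} shows that (6) implies (2). It remains to prove that (5) implies (6).

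Assume (5), and suppose that (6) fails for some $\pi$. The $G$-finite elements are dense in $A$, and the norms of approximating maps are controlled by their values at $1$. So the approximation already fails on some finite dimensional invariant subspace $F$ containing $1$. By the Hahn--Banach theorem, there is a bounded real-linear functional $\Lambda$ on $\Hom(F,A_\pi)\oplus\Hom(F,A_{\overline\pi})$ such that
\begin{equation}\label{eq:separate}
\Lambda(\iota,\iota)<0\qquad\text{and}\qquad\Lambda(\Phi_y,\Phi_{\overline y})\geq0\ \text{ for every $\pi$-row }y.
\end{equation}
After averaging over $G$, the functional $\Lambda$ is built from finitely many $G$-finite functionals on $A$. By Lemma \ref{lem:dominate}, they are normal in the GNS representation of an invariant state. Let $M$ be the weak closure of $A$ in this representation. By Kaplansky's theorem and averaging, every $\pi$-row in $M$ is a bounded strong* limit of $\pi$-rows in $A$. So \eqref{eq:separate} holds for all $\pi$-rows in $M$.

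Disintegrate the covariant system over the fixed point algebra of the center of $M$; see Section X.3 in \cite{Tak}. We get $M=\int^\oplus M_x\,d\nu(x)$ and $\Lambda=\int\Lambda_x\,d\nu(x)$. For almost every $x$, the algebra $A$ maps equivariantly onto a weakly dense subalgebra of $M_x$, and $G$ acts ergodically on the center of $M_x$. Multiplying a $\pi$-row by an invariant central projection gives a $\pi$-row. Hence, for almost every $x$, we have $\Lambda_x(\Phi_y,\Phi_{\overline y})\geq0$ for all $y$ in a countable dense set of $\pi$-rows in $A$, and therefore for all $\pi$-rows in $M_x$. On a set of positive measure we also have $\Lambda_x(\iota,\iota)<0$. Replacing $M$ by one such $M_x$, we may assume that $G$ acts ergodically on the center of $M$.

The center is then $L^\infty(G/H)$ for a closed subgroup $H$. By the imprimitivity theorem (Section X.4 in \cite{Tak}), $M$ is induced from an action of $H$ on a factor $M_0$. That is, $M$ consists of the bounded measurable functions $x\colon G\to M_0$ with $x(gh)=h^{-1}\cdot x(g)$, and $G$ acts by left translation. Elements of $A$ have norm-continuous orbits, so they are given by continuous functions. Evaluation at the identity gives an $H$-equivariant homomorphism $\eta\colon A\to M_0$, and $a\in A$ corresponds to the function $g\mapsto\eta(\alpha_{g^{-1}}(a))$. The image of $\eta$ is weakly dense in $M_0$, because that of $A$ is weakly dense in $M$. The kernel $P$ of $\eta$ is prime, hence primitive, and $H\subseteq G_P$. By (5), Proposition \ref{prop:factor} applies to $A/P\subseteq M_0$, to $\eta(F)$ and to $\pi|_H$.

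For an $H$-equivariant map $\Phi\colon\eta(F)\to(M_0)_\pi$, define $\widetilde\Phi\colon F\to M_\pi$ by
\[\widetilde\Phi(a)(g)=\pi(g)\,\Phi(\eta(\alpha_{g^{-1}}(a)))\,\pi(g)^*.\]
Use the same formula for $\overline\pi$. The assignment $\Phi\mapsto\widetilde\Phi$ is weak* continuous because $F$ is finite dimensional, and it takes $\iota$ to $\iota$. If $z$ is a $\pi|_H$-row in $M_0$, then $y(g)=z\pi(g)^*$ defines a $\pi$-row in $M$, with $\widetilde{\Phi_z}=\Phi_y$ and $\widetilde{\Phi_{\overline z}}=\Phi_{\overline y}$. So $(\iota,\iota)$ lies in the weak* closed convex cone generated by the pairs $(\Phi_y,\Phi_{\overline y})$, for $\pi$-rows $y$ in $M$. This contradicts \eqref{eq:separate}.
\end{proof}

\section{Comparison with other notions of noncommutative freeness}

In this section, $\alpha$ is an action of $G$ on a separable, unital, nuclear \ca\ $A$. We begin with freeness on the primitive ideal space. The next result extends Theorem 4.2 in \cite{G1} to arbitrary compact groups and to noncommutative algebras, at the price of the factor $\JS$.

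\begin{cor}\label{cor:prim}
If $G$ acts freely on $\Prim(A)$, then $\dimRok(\alpha\otimes\id_\JS)\leq1$. If $A$ is of type I and $\dimRok(\alpha\otimes\id_\JS)<\infty$, then $G$ acts freely on $\Prim(A)$.
\end{cor}
\begin{proof}
In the first case, condition (4) of Theorem \ref{thm:main} involves only the trivial group. In the second, $A/P$ contains the compact operators on some Hilbert space $\Hi$ as its minimal ideal. Then $A/P\subseteq\B(\Hi)$ is a traceable covariant factor representation for $G_P$. A minimal action on $\B(\Hi)$ is an action of the trivial group, so $G_P$ is trivial by (F3).
\end{proof}

\subsection{Quasi-product actions}
We now replace (F2) by a condition that does not mention $B$. Consider the following property of an action of $H$ on a \ca\ $C$.
\begin{enumerate}
\item[(Q)] There is an invariant pure state on $C$ whose GNS representation is faithful.
\end{enumerate}
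It holds for the quasi-product actions of Bratteli, Elliott and Kishimoto. More precisely, let $H$ act faithfully on a separable prime \ca\ $C$. By Theorem 1 in \cite{BEK}, each of the following conditions implies (Q).
\begin{enumerate}
\item[(Q1)] There is $\delta>0$ such that $\sup\{\|xby\|\colon b\in C^H,\ \|b\|\leq1\}\geq\delta\|x\|\|y\|$ for all $x,y\in C$.
\item[(Q2)] Some faithful irreducible representation of $C$ restricts to an irreducible representation of $C^H$.
\item[(Q3)] $H$ is abelian, $C\rtimes H$ is prime, and the dual automorphism of every nontrivial character is properly outer.
\end{enumerate}

\begin{thm}\label{thm:quasiproduct}
Suppose that, for every $P\in\Prim(A)$ and every closed subgroup $H$ of $G_P$, the action of $H$ on $A/P$ satisfies (F1), (Q) and (F3). Then $\dimRok(\alpha\otimes\id_\JS)\leq1$. If $\alpha$ is conjugate to $\alpha\otimes\id_\JS$, then these conditions are also necessary for $\dimRok(\alpha)<\infty$.
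\end{thm}
\begin{proof}
Set $C=A/P$. For the first claim, we show that (F1) and (Q) imply (F2). Let $\Hi$ be the GNS space of a state as in (Q). The kernel of the action of $C^H$ on $\Hi^H$ is $I^H$ for an invariant ideal $I$, by (F1). The ideal $I$ annihilates the dense subspace $C\Hi^H$, so $I=0$.

Let $J$ be a nonzero ideal of $(C\otimes B)^H$, and let $T\in J_+$ be nonzero. Then $(E\otimes\id)(T)$ is a nonzero positive element of $C^H\otimes B^H$. So some unit vector in $\Hi^H$ gives an invariant pure state $\omega$ for which $b=(\omega\otimes\id)(T)$ is a nonzero element of $B^H_+$.

Let $\mathcal L$ be the left kernel of $\omega$. Let $(u_\lambda)$ be an invariant approximate unit for $\mathcal L\cap\mathcal L^*$, and set $e_\lambda=1-u_\lambda$. Then $\|e_\lambda\|=1$. Since $\ker\omega=\mathcal L+\mathcal L^*$, we have $\|e_\lambda xe_\lambda-\omega(x)e_\lambda^2\|\to0$ for all $x\in C$. Hence some $e=e_\lambda$ satisfies
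\[\|(e\otimes1)T(e\otimes1)-e^2\otimes b\|<\|b\|/4.\]
The image of $e^2\otimes b$ modulo $J$ therefore has norm less than $\|b\|/4$. So $J$ contains the nonzero element $(e^2-\frac12)_+\otimes(b-\frac12\|b\|)_+$, which proves (F2).

For the second claim, Theorem \ref{thm:main} gives (F1) and (F3). The action $\gamma$ of $H$ on $C$ is $T$-free and absorbs $\id_\JS$, so it has two towers. It is faithful by Lemma \ref{lem:full}. We verify (Q1) with $\delta=\frac12$.

Let $\Theta_0,\Theta_1\colon C(H,C)\to C_{\infty,\gamma}$ be the order zero maps from the proof of Theorem \ref{thm:necessary}. They are $C$-bimodule maps. Let $x,y\in C$ and let $a\in C$ be a contraction. For some $j$, we have $\|\Theta_j(1\otimes xay)\|\geq\frac12\|xay\|$. The map $\Theta_j$ corresponds to a homomorphism on $C_0((0,1]\times H,C)$. So there are seminorms $\|\cdot\|_k$ on $C$, for $k\in H$, such that
\[\|\Theta_j(f)\|=\sup_{k\in H}\|f(k)\|_k\qquad\text{for all }f\in C(H,C).\]
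The function $b_k(h)=\gamma_{hk^{-1}}(a)$ is a fixed point of $C(H,C)$, and $b_k(k)=a$. Therefore
\[\sup_k\|x\Theta_j(b_k)y\|\geq\sup_k\|xay\|_k\geq\tfrac12\|xay\|.\]
Each $\Theta_j(b_k)$ is represented by a sequence of contractions in $C^H$. Since $C$ is prime, $\sup_a\|xay\|=\|x\|\|y\|$, and (Q1) follows.
\end{proof}

\subsection{Finite groups and abelian groups}
We use the following facts from \cite{OP}; see also \cite{KM}. An automorphism of a separable \ca\ $D$ is properly outer if and only if its fixed point set in the spectrum $\widehat D$ has empty interior. Moreover, let $\Gamma$ be $\Z$ or a cyclic group of prime order, acting on $D$. If $D$ and $D\rtimes\Gamma$ are prime, then the nontrivial elements of $\Gamma$ act by properly outer automorphisms. The fixed point set of an automorphism is contained in those of its powers. So, for a discrete group acting on a prime algebra $D$, all nontrivial elements are properly outer provided that $D\rtimes\Gamma$ is prime for all cyclic subgroups $\Gamma$.

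\begin{thm}\label{thm:abelian}
Suppose that $G$ is finite or abelian. Then $\dimRok(\alpha\otimes\id_\JS)<\infty$ if and only if, for every closed subgroup $H$ of $G$, every trace on $A\rtimes H$ is dual.
\end{thm}
\begin{proof}
Necessity follows from Theorem \ref{thm:necessary} and Proposition \ref{prop:permanence}. Conversely, let $P\in\Prim(A)$, let $H\subseteq G_P$ be a closed subgroup, and set $C=A/P$. The hypothesis passes to quotients. So (F1) holds for the action on $C$ of every closed subgroup $K$ of $H$. In particular, the action is faithful, and $C\rtimes K$ is prime by Remark \ref{rem:basic}. By Theorem \ref{thm:quasiproduct}, it suffices to verify (F3) and (Q).

Let $C\subseteq M$ be a traceable covariant factor representation, with trace $\tau$. We claim that $M^K$ is a factor for every $K$. Let $z$ be a central projection of $M^K$, and let $\sigma$ be the trace $\tau(z\,\cdot)$ on $C^K$. By (F1), $\sigma\circ E$ is a trace on $C$. On each algebra $C_k$ of Remark \ref{rem:traceable}, it is given by $a\mapsto\tau(az)$. So $z$ is a scalar by \eqref{eq:scalar}, applied to $K$. This proves the claim.

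Suppose that $H$ is finite. If $\alpha_h=\Ad(u)$ on $M$, then $u$ is central in $M^{\langle h\rangle}$, so $h=1$. Thus the action on $M$ is outer, and hence minimal.

Suppose that $H$ is abelian. It acts ergodically on $N=(M^H)'\cap M$. If $N\neq\C$, then $N$ contains a unitary eigenvector $u$ for a nontrivial character $\chi$. The fixed point algebra of $\ker\chi$ is generated by $M^H$ and $u$, so $u$ is central in it. This contradicts the claim. So (F3) holds in both cases.

We turn to (Q). Suppose that $H$ is abelian. For a character $\chi$, the algebra $(C\rtimes H)\rtimes\langle\chi\rangle$ is Morita equivalent to $C\rtimes\ker\chi$, which is prime. By the facts recalled above, (Q3) holds.

Suppose that $H$ is finite. Then $\alpha_h$ is properly outer on $C$ for all $h\neq1$. The pure states $\phi$ that are not equivalent to $\phi\circ\alpha_h$ form a $G_\delta$ set. This set is dense, because the map from pure states to $\widehat C$ is open. The pure states with faithful GNS representation also form a dense $G_\delta$ set, because $C$ is prime. By Baire's theorem, there is a faithful irreducible representation $\Pi$ such that the representations $\Pi\circ\alpha_h$, for $h\in H$, are pairwise inequivalent. The image of their direct sum is then weakly dense in a direct sum of type I factors, which $H$ permutes freely and transitively. Averaging shows that $\Pi(C^H)$ is irreducible, so (Q2) holds.
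\end{proof}

After tensoring with $\OI$, only the ideals remain. The condition that every ideal of $A\rtimes H$ be induced from an invariant ideal of $A$ is the hereditary saturation of \cite{Phi}.

\begin{cor}\label{cor:Oinfty}
The following are equivalent.
\begin{enumerate}
\item $\dimRok(\alpha\otimes\id_{\OI})<\infty$.
\item $\dimRok(\alpha\otimes\id_{\OI})\leq1$.
\item For every $G$-algebra $B$, every ideal of $(A\otimes B)^G$ is $I^G$ for an invariant ideal $I$ of $A\otimes B$.
\end{enumerate}
If $G$ is finite or abelian, they hold if and only if the restriction of $\alpha$ to every closed subgroup is hereditarily saturated.
\end{cor}
\begin{proof}
For any \ca\ $D$, the traces on $D\otimes\OI$ are the maps $\tau_{J\otimes\OI}$, for ideals $J$ of $D$. Since $\OI\cong\OI\otimes\JS$, the result follows from Theorems \ref{thm:main} and \ref{thm:abelian}, applied to $\alpha\otimes\id_{\OI}$.
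\end{proof}

\begin{eg}
The elementary direction, Theorem \ref{thm:necessary}, already decides two examples left open in \cite{G1}. The gauge action on $\mathcal O_2$ has infinite Rokhlin dimension, because the tracial state of its fixed point algebra does not extend. The circle action on the universal UHF-algebra in Example 3.15 of \cite{G1} also has infinite Rokhlin dimension. Its fixed point algebra is commutative and nontrivial, so it has ideals that do not come from the ambient simple algebra. The second conclusion also follows from \cite{GHS}.
\end{eg}

\section{Outlook and open problems}

For groups that are neither finite nor abelian, our criteria involve either auxiliary algebras or the conditions (Q) and (F3). We have not shown that these can be dispensed with.

\begin{qst}
Does Theorem \ref{thm:abelian} hold for all second countable compact groups?
\end{qst}

Nuclearity was needed for Propositions \ref{prop:F} and \ref{prop:factor}, while Theorem \ref{thm:towers} uses only exactness.

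\begin{pbm}
Find a criterion for the existence of linear towers for actions on exact \ca s that are not nuclear.
\end{pbm}

Finally, Definition \ref{df:linear} has an evident approximate version for noncompact groups. The reduction to factors in Theorem \ref{thm:main} does not carry over, since ergodic actions of such groups need not be transitive.

\begin{pbm}
Characterize finite Rokhlin dimension, in terms of traces on crossed products, for $\JS$-stable actions of $\Z$ and of $\mathbb R$ on arbitrary separable nuclear \ca s.
\end{pbm}

\end{document}
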